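# Linear probing without rebuilds, and external hashing without free space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bender, Kuszmaul and Kuszmaul showed that linear probing at load factor $1-1/x$ can take $\tilde O(x)$, or even $O(x)$, amortized time per operation if the table is periodically rebuilt. With blocks of size $B$ they obtained $1+o(1)$ block transfers per operation when $x=o(B)$. We remove the rebuilds from the first result and the restriction on the load from the second.

First, linear probing can support arbitrarily long sequences of insertions of new keys, deletions and queries in $O(x\log^2x)$ expected time each, without ever moving a key. Any such scheme needs $\Omega(x\log^{3/2}x)$ time. Second, $1+o(1)$ block transfers suffice at load factor exactly $1$ whenever $B=\omega(\log n)$. For $B=\Omega(\log^2 n)$ the cost is $1+O(1/\sqrt B)$, which is optimal.

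## 1. Previous work and new results

Operation sequences are fixed in advance. Insertions are of absent keys and deletions are of present keys. Hash functions are fully random, and their values are treated as real numbers with unit-cost arithmetic. Logarithms are to base 2.

### Linear probing

Bender, Kuszmaul and Kuszmaul [1, Theorems 2 and 3] proved an amortized $\tilde O(x)$ bound for ordered linear probing with tombstones, and an $O(x)$ bound for graveyard hashing. Braverman and Kuszmaul [2] sharpened the first bound to $\Theta(x\log^{3/2}x)$. They extended it to unordered tables when inserted keys are new and deleted keys are random. All these results use periodic rebuilds.

A linear-probing table is *stable* if an insertion scans $h(u),h(u)+1,\dots$, places $u$ in a free slot (not necessarily the first), and leaves it there until it is deleted. For **insertion-only** workloads, Krapivin, Kuszmaul and Wang [3] gave a stable table with $O(x\log x)$ insertions and $O(x\log^2x)$ negative queries, and proved an $\Omega(x\sqrt{\log x})$ lower bound. Zamir [4] gave an $O(x\log^3x)$ bidirectional scheme, and showed that $o(x^2)$ is impossible at all loads simultaneously.

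Sanders [5] studied stable linear probing with deletions experimentally. I know of no previous $o(x^2)$ bound for it on workloads of unbounded length.

**Theorem 1.** Let $n$ be sufficiently large and $2\le x\le n^{1/10}$. There is a stable linear-probing table with $n$ slots with the following guarantee. Consider a sequence of any length in which the load never exceeds $1-1/x$ and no key is inserted twice. Then every insertion, deletion and query takes $O(x\log^2x)$ expected time, without amortization.

The table uses $O(n/(x\log^2x))$ auxiliary words in expectation. An insertion fails to obtain a slot with probability $\exp(-\Omega(n^{1/10}))$, and its key is then kept in auxiliary memory.

**Theorem 2.** Let $x\ge2$ and let $n$ be sufficiently large in terms of $x$. For every stable linear-probing rule, there is such a sequence on which the expected average number of probes per insertion is $\Omega(x\log^{3/2}x)$.

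So the $\tilde O(x)$ bound needs no rebuilds, tombstones, reordering or amortization, whatever the order of deletions. Graveyard hashing's $O(x)$ is impossible without moving keys. Theorem 1 leaves a $\sqrt{\log x}$ gap and, unlike [1], does not cover reinsertion of deleted keys.

### External memory

A block holds $B$ indivisible records. As in [1], bringing a block into memory and writing it back counts as one transfer, and computation is free. A word holds a record or $\Theta(\log n)$ bits.

| | Load factor | Transfers per operation |
|---|---|---|
| Jensen and Pagh [6] | $1-O(1/\sqrt B)$ | $1+O(1/\sqrt B)$ |
| Graveyard hashing [1, Theorem 4] | $1-1/x$ | $1+O(x/B)$ |
| Partner hashing [7] | $1$ | $O(1)$ |
| **Theorem 3** | $1$ | $1+O(1/\sqrt B+(\log n)/B)$ |

Catalan hashing [8] extends graveyard hashing to variable-length items, with the same bound for unit-length items.

**Theorem 3.** There is a constant $C$ such that the following holds. Let $B\ge C\log n$, let internal memory have $CB$ words, and put $\gamma=B^{-1/2}+(\log n)/B$. There is a dynamically resized hash table for up to $n$ records such that, on every operation sequence (reinsertions allowed):

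1. Between operations, the disk consists of consecutive, completely full blocks of distinct current records, and nothing else. The other $O(B)$ records are in internal memory.
2. Each query costs at most $1+O(\gamma)$ expected transfers.
3. Each update costs at most $1+O(\gamma)$ expected amortized transfers.

**Theorem 4.** There are constants $c,C'>0$ such that the following holds for $B\ge C'$, $N\ge C'B$ and a universe of at least $N^3$ keys. Suppose a structure stores any $N$ records in the first $\lfloor(1+B^{-1/2})N/B\rfloor$ blocks and an internal memory. Suppose this memory has at most $cN/B$ bits and holds at most $cN/B$ records, and that a successful query must see the record. Then some successful query costs at least $1+c/\sqrt B$ expected transfers, even if the structure is static and randomness is free.

Theorem 3 improves the bound of [1] whenever $x\gg\sqrt B+\log n$, and its cost does not depend on $x$. For $B=\Omega(\log^2n)$ and small internal memory, Theorem 4 shows that it is optimal at every load from $1-B^{-1/2}/2$ to $1$. Unlike graveyard hashing, this table needs to know $B$ and is not a linear-probing table.

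## 2. Proof of Theorem 1

We route keys down binary trees. At each node a key draws a "left" or "right" token from an urn, and it returns the token when deleted. Drawing without replacement keeps the two children balanced, and the distribution of the urn is unaffected by the order of deletions. Making the urn larger than necessary keeps each draw nearly fair, which lets the key stay near its hash.

The descent map is the hierarchical transport map of Ajtai, Komlós and Tusnády [9]. The new ingredient is the system of oversized urns that drives it.

### 2.1 The table

Increasing $x$ by a constant factor, assume it is a sufficiently large power of two. Put $\varepsilon=1/x$ and $\ell=\log x$. Let $q$ be the least power of two with $q\ge a\ell$, for a large constant $a$. Set
$$L=x^3,\qquad b=xq^2,\qquad \delta=\frac1{xq},\qquad \eta=L^{-7}.$$
Thus $b=\Theta(x\log^2x)$ and $\delta b=q$. Discard fewer than $L$ slots so that $L$ divides $n$. The load is then at most $1-\varepsilon/2$.

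Cut the circular array into $m=n/L$ *regions* of length $L$. Halve each region repeatedly to obtain a binary tree whose leaves have length $b$. Its height is $H\le2\ell$. Nodes at depth $j$ have length $L_j=L/2^j$, so $\sum_{j<H}1/L_j\le1/b$.

An internal node at depth $j$ has an urn with
$$c_j=(1-\varepsilon/8)L_j+(\delta L_j)^2$$
tokens, half marked left and half right. The number $c_j$ is an even integer. A leaf has $(1-\varepsilon/8)b$ *primary* slots and an urn with that many unmarked tokens. Its other slots are *reserve* slots. Urns are stored as counters.

Each key has a uniform hash $z(u)\in[0,n)$ and belongs to the region containing $z(u)$. Its probe sequence starts at the uniform slot $h(u)=\lfloor z(u)\rfloor-2b \pmod n$. Each region counts its present keys and keeps a list of its *exceptional* keys, defined next.

**Insertion.** If at least $(1-\varepsilon/4)L$ present keys belong to $u$'s region, then $u$ is *rejected*. Otherwise $u$ descends from the root, with $y\in[0,1)$ initially the relative position of $z(u)$ in the region.

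- At an internal node, let $p$ be the fraction of the remaining tokens that are marked left. If $y<p$, take a left token, go left, and replace $y$ by $y/p$. Otherwise take a right token, go right, and replace $y$ by $(y-p)/(1-p)$.
- At a leaf, take a token.
- On meeting an empty urn, stop.

Let $z_j$ be the point at relative position $y$ in the node reached at depth $j$, so $z_0=z(u)$. The descent *succeeds* if it obtains a leaf token and $|z_H-z_0|\le b$. In that case $u$ takes a free primary slot of the leaf. Such a slot exists because every key in a primary slot holds a token of that leaf. The whole leaf lies within the first $4b$ probes of $u$.

A key is exceptional if it is rejected or its descent fails. It **keeps any tokens it took**, and its hash and last token are recorded in its region's list. It takes the first free reserve slot after the end of its region, scanning cyclically. If there is none, it is stored in the list itself.

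**Query.** Scan $4b$ slots from $h(u)$ and examine the region's list. If the list contains $z(u)$ but not the key itself, continue scanning until $u$ is found.

**Deletion.** Find the key, free its slot, return its tokens, and update the region's count and list. The tokens are determined by the key's slot or by its list entry.

### 2.2 Descents almost always succeed

In this subsection, condition on the regions of all keys. This determines which keys are rejected. The initial values $y$ remain independent and uniform.

Fix a time. Let $\mathcal F_j$ consist of all left/right choices made so far at depths less than $j$. Let $N_v$ be the number of tokens missing from node $v$.

**Lemma 5.** If $v$ has depth $j$, then $\mathcal F_j$ determines $N_v$. If also $j<H$, then given $\mathcal F_j$, the number of left tokens at $v$ is distributed as in a uniformly random subset of $r=c_j-N_v$ of its $c_j$ tokens.

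*Proof.* An inserted key is new, so its $y$ is uniform and independent of the state. Given its choices so far, the rescaled $y$ is again uniform, so the key goes left with probability $p$. The choices therefore have the same joint law as in a process where tokens are labelled and each draw takes a uniformly random remaining token, using fresh randomness.

In that process, events at depths less than $j$ do not depend on deeper draws, because failed keys keep their tokens. Condition on those depths. Node $v$ then sees a fixed sequence of arrivals and departures, and the set of arrivals that find its urn empty is also fixed.

By induction, the map from the present token holders to their tokens is a uniformly random injection. Indeed, a draw extends the injection uniformly, and a deletion restricts it to a fixed subset. ∎

Let $\xi$ be the number of remaining left tokens minus $r/2$. Given $\mathcal F_j$, it is symmetric about $0$. Hoeffding's bound for sampling without replacement [10] gives
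$$\mathbb E[e^{t\xi}\mid\mathcal F_j]\le e^{t^2r/8}\qquad(t\in\mathbb R).\tag{1}$$

Call a node $v$ at depth $j$ *crowded* if $N_v\ge(1-\varepsilon/8)L_j$.

**Lemma 6.** A fixed node is crowded with probability at most $\exp(-q^2/(1024\ell))$.

*Proof.* Let $v_0,\dots,v_k$ be the path from the root to the node, and put $s_j=1-\varepsilon/8-N_{v_j}/L_j$. The rejection rule ensures $s_0\ge\varepsilon/8$.

For $j<k$, the urn at $v_j$ has $r=(\delta L_j)^2+s_jL_j$ tokens. The number of present keys that it has sent to $v_{j+1}$ is $N_{v_j}/2\pm\xi$, with the sign fixed by the path. Hence $s_{j+1}\ge s_j\mp2\xi/L_j$. For $t\ge0$, (1) gives
$$\mathbb E[e^{-ts_{j+1}}\mid\mathcal F_j]\le e^{t^2\delta^2/2}\exp\!\Big(-t\Big(1-\frac{t}{2L_j}\Big)s_j\Big).$$

Take $t_k=t=b/(32\ell)$ and $t_j=t_{j+1}(1-t_{j+1}/(2L_j))$. Since $t\le b$ and $\sum_{j<k}1/L_j\le1/b$, every $t_j$ lies in $[t/2,t]$. Iterating,
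$$\Pr[s_k\le0]\le\mathbb E e^{-ts_k}\le\exp\!\Big(\ell t^2\delta^2-\frac{t\varepsilon}{16}\Big)=\exp\!\Big(-\frac{q^2}{1024\ell}\Big).\qquad∎$$

**Lemma 7.** A descent started at a fixed time in a fixed region, with a fresh uniform $y$, fails with probability at most $\eta$.

*Proof.* Condition on the initial $y$, which is independent of the state. Then $\mathcal F_j$ determines the node reached at depth $j$, the current $y$, and whether that node is crowded.

Suppose the node is internal and not crowded. Its urn then has $r\ge(\delta L_j)^2$ tokens. Put $Z_j=L_j(p-\frac12)=L_j\xi/r$. This variable is conditionally symmetric, and by (1),
$$\mathbb E[e^{tZ_j}\mid\mathcal F_j]\le e^{t^2/(8\delta^2)}.\tag{2}$$
Substituting the update rule for $y$ gives
$$z_{j+1}-z_j=-Z_jw_p,\qquad w_p=\min\Big\{\frac yp,\frac{1-y}{1-p}\Big\}\in[0,1],$$
where division by zero gives $+\infty$. Write this increment as $M_j+D_j$, with
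$$M_j=-Z_j\frac{w_p+w_{1-p}}2,\qquad D_j=-Z_j\frac{w_p-w_{1-p}}2.$$

Replacing $p$ by $1-p$ changes the sign of $M_j$, so $M_j$ is conditionally symmetric. Also $|M_j|\le|Z_j|$. Therefore
$$\mathbb E[e^{tM_j}\mid\mathcal F_j]=\mathbb E[\cosh(tM_j)\mid\mathcal F_j]\le\mathbb E[\cosh(tZ_j)\mid\mathcal F_j],$$
and $M_j$ also satisfies (2).

On $[\frac14,\frac34]$, the function $p\mapsto w_p$ is 16-Lipschitz, so $|w_p-w_{1-p}|\le32|p-\frac12|$. Outside that interval this inequality is trivial. Thus $|D_j|\le16Z_j^2/L_j$.

Set $Z_j=M_j=D_j=0$ from the first crowded node onwards. Each $M_j$ is determined by $\mathcal F_{j+1}$, so the bounds (2) multiply. Markov's inequality gives
$$\Pr\Big[\Big|\sum_jM_j\Big|>\frac b2\Big]\le2e^{-q^2/(4\ell)},\qquad \Pr\Big[\max_j|Z_j|>\frac b8\Big]\le2He^{-q^2/32}.$$
By Lemma 6, the region contains a crowded node with probability at most $Le^{-q^2/(1024\ell)}$.

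If none of these three events occurs, then no urn on the path is empty and $\sum_j|D_j|\le b/4$, so the descent succeeds. For large $a$, the three probabilities sum to at most $x^{-21}=\eta$. ∎

### 2.3 Exceptional keys are cheap

We now drop the conditioning on regions. At a fixed time, the expected number of keys belonging to a region is at most $(1-\varepsilon/2)L$. By a Chernoff bound, the region is at the rejection threshold with probability $e^{-\Omega(\varepsilon^2L)}\le\eta$. This remains true if we condition on the regions of two specified keys.

With Lemma 7, each key is therefore exceptional with probability at most $2\eta$, also under that conditioning. In particular, the list examined by any operation has expected length at most $1+2L\eta$.

Call a region *full* if all its reserve slots are occupied.

**Lemma 8.** For integers $1\le w\le m/3$, the probability that a given key is exceptional and passes at least $2w$ full regions is at most $2e^{-w/(4L^2)}$.

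*Proof.* Call such a key *far*, and let $\rho$ be the supremum over all keys of the probability of being far. Consider the state just before a key $u$ is inserted. Let $\pi_i$ be the probability, given this state, that a new key belonging to region $i$ would be exceptional. Let $W_i$ be $\pi_i$ plus the number of present exceptional keys belonging to region $i$.

*Step 1: concentration.* Let $\mathcal B$ be the event $\sum_{i=1-2w}^{w}W_i>w/(2L)$, with indices modulo $m$. We claim that
$$\Pr[\mathcal B]\le e^{-w/(4L^2)}.\tag{3}$$
We have $W_i\le V_i+Y_i$, where:

- $V_i$ is the number of present keys of region $i$ whose descent failed, plus the probability that a new descent there would fail.
- $Y_i$ is the number of present rejected keys of region $i$, plus $1$ if the region is at the rejection threshold.

Given the regions of all keys, the $V_i$ are independent and lie in $[0,L]$. By Lemma 7 their conditional means are at most $L\eta$. So the conditional mean of $e^{V_i/L}$ is at most $1+2\eta$.

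Each $Y_i$ is an increasing function of the indicators "key $v$ belongs to region $i$". These balls-in-bins indicators are negatively associated [11], so $\mathbb E\prod_ie^{Y_i/L}\le\prod_i\mathbb Ee^{Y_i/L}$.

We have $\Pr[Y_i>0]\le(L+1)\eta$. Also $Y_i-1$ is at most a binomial variable of mean at most $L$, so $\mathbb Ee^{2Y_i/L}=O(1)$. By Cauchy–Schwarz, $\mathbb Ee^{Y_i/L}\le1+O(\sqrt{L\eta})=1+O(L^{-3})$.

Hence $\Pr[\mathcal B]\le\exp(O(wL^{-3})-w/(2L^2))$, which proves (3).

*Step 2: a bound on $\rho$ in terms of itself.* Let $\mathcal A$ be the event that regions $1,\dots,w$ are full. The process is invariant under rotation by whole regions, so
$$\Pr[u\text{ is far}]=\frac1w\sum_{i=1-w}^{0}\mathbb E\big[\pi_i\,\mathbf 1\{i+1,\dots,i+2w\text{ are full}\}\big]\le\Pr[\mathcal B]+\frac{\Pr[\mathcal A\setminus\mathcal B]}{2L}.$$

On $\mathcal A$, at least $2w$ keys occupy reserve slots in regions $1,\dots,w$. Those that are not far belong to regions in $[1-2w,w]$. So on $\mathcal A\setminus\mathcal B$, at least $w$ of them are far.

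The expected number of far keys in the table is at most $n\rho$. By rotation invariance, the expected number stored in these $w$ regions is at most $wL\rho$. Markov's inequality gives $\Pr[\mathcal A\setminus\mathcal B]\le L\rho$. Taking the supremum over $u$ yields $\rho\le e^{-w/(4L^2)}+\rho/2$. ∎

A key passes at most $m$ regions. The contribution of the exceptional case to its expected scan length is therefore at most
$$O(L)\Big(\eta+\sum_{w=1}^{\lfloor m/3\rfloor}\min\{\eta,e^{-w/(4L^2)}\}\Big)=O(L^3\sqrt\eta)=O(1),$$
where we bound each minimum by the geometric mean. Every operation thus takes $O(b)=O(x\log^2x)$ expected time.

Lemma 8 with $w=\lfloor m/3\rfloor$ bounds the probability of finding no slot by $\exp(-\Omega(n/x^9))$. The counters take $O(n/b)$ words, and the lists take $O(\eta n)$ words in expectation. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

We adapt the path-surplus argument of [1, 2] to arbitrary placement rules. It uses the following result of [2, Section 3], which is closely related to Shor's lower bound for upright matching [12].

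> Place independent homogeneous Poisson sets of blue and red points in a rectangle, each with expected size $\Lambda$. Over all regions lying below an increasing path, maximize the number of blue points minus the number of red points. For large $\Lambda$, the expected maximum is at least $c_0\sqrt\Lambda\log^{3/4}\Lambda$, where $c_0>0$ is a constant.

We may assume that $x$ is large. Insert $N=\lfloor(1-1/x)n\rfloor$ keys. Then perform $n$ rounds, each deleting a uniformly random present key and inserting a new one. It suffices to prove the bound for this random sequence.

Generate the deletion in round $t$ by choosing an independent uniform $y_t\in[0,n)$. If slot $\lfloor y_t\rfloor$ is occupied, delete its key. Otherwise delete a uniformly random present key, and call this deletion *extra*. Given the past, the deleted key is uniform. The expected number of extra deletions is $n-N$.

Write the hash of the key inserted in round $t$ as $\lceil z_t\rceil \bmod n$, with $z_t$ uniform in $[0,n)$. Draw a red point at $(y_t,2t-1)$ and a blue point at $(z_t,2t)$.

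For integers $i$ and $\Lambda$, let $\sigma_i$ be the maximum above for the points over the cyclic interval $I=[i,i+\Lambda)$. Let $D$ be a maximizing region. Within this rectangle, $D$ is closed under moving right or backwards in time.

An insertion whose point lies in $D$ either probes slot $i+\Lambda$ or fills a vacancy in $I$ to the right of its point. That vacancy existed before the first round, or came from an extra deletion, or came from a red point in $D$. Each vacancy is filled at most once. So at least $\sigma_i-F_i$ insertions probe slot $i+\Lambda$, where $F_i$ counts the initial vacancies and extra deletions in $I$.

Sum over $i$. Since $\mathbb E\sum_iF_i=2\Lambda(n-N)$, the expected number of probes per round is at least
$$\mathbb E\sigma_0-2\Lambda(n-N)/n.$$

Fix $\Lambda$ and let $n\to\infty$. After rescaling time, the points over $I$ converge to two independent Poisson processes. The variable $\sigma_0\ge0$ depends only on the colours and coordinate orders of the points. By Fatou's lemma, the limit inferior of the displayed bound is at least $c_0\sqrt\Lambda\log^{3/4}\Lambda-2\Lambda/x$. For $\Lambda=\lceil(c_0/8)^2x^2\log^{3/2}x\rceil$ this is $\Omega(x\log^{3/2}x)$. ∎

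## 4. Proof of Theorem 3

As in [6], most records live in their home block and a few take longer to find. We use those few records as movable filler. An insertion pushes one filler record from its block into internal memory, and a deletion pulls one in. Each move can be logged in data that is already in memory.

We store metadata in the order of the records, a standard device in implicit data structures [13, 7]. A full block has $B!$ orderings, so for large $B$ it can encode $\frac12B\log B$ *hidden bits*. These bits can be read or changed whenever the block is in memory, and re-encoded when its records change.

### 4.1 Layout

Put
$$\lambda=\lceil\log n\rceil,\qquad K=\lfloor\min\{\sqrt B,B/\lambda\}\rfloor,\qquad G=20(K+\lambda).$$
Then $1/K$, $K/B$ and $G/B$ are all $O(\gamma)$. For large $C$ we also have $G\le B/1000$.

Time is divided into epochs, with a reorganization after each. Let an epoch begin with $N$ records. If $N\le1000B$, it lasts $B$ updates and runs in internal memory. Otherwise it lasts $R$ updates and uses $m$ *home blocks*, where
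$$R=\lfloor KN/B\rfloor,\qquad m=\lfloor(N-R)/B\rfloor.$$
In this case $B\le N/m\le1.003B$ and $R\le N/\lambda$. The epoch boundaries do not depend on any hash values.

A key has a uniform hash $z(u)\in[0,1)$, and its home is block $1+\lfloor mz(u)\rfloor$. Independent hash functions give it a *short fingerprint* of $2\lceil\log B\rceil$ bits and a *long fingerprint* of $3\lambda$ bits.

**Residents and exiles.** Let $X_i$ be the number of initial keys with home $i$. The $\min\{X_i,B-G\}$ of them with smallest hashes are *residents* of block $i$. All other initial keys are *exiles*.

Exiles are kept in $m+1$ first-in-first-out queues. Queue $i\le m$ occupies all the cells of block $i$ not used by residents. Queue $m+1$, the *tail*, holds the remaining exiles. Initially the exiles fill queues $1,2,\dots,m+1$ in increasing order of hash. Every queue starts nonempty, and the tail starts with between $R$ and $R+B$ records.

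**Tickets and logs.** The $k$th record enqueued in queue $j$ receives the *ticket* $(j,k)$. Let $d_j$ count the dequeues from queue $j$. If $k>d_j$, the holder of ticket $(j,k)$ is at position $k-d_j$ of that queue.

Each queue has an append-only log. Its $k$th entry gives the long fingerprint and the new ticket of the $k$th record dequeued. Logs are cut into pages of $K$ entries, and a page takes $O(K\lambda)=O(B)$ bits.

**Headers.** Half the hidden bits of home block $i$ form its header, which contains:

- The members of queue $i$ in order. Each is given by its hash rank within the block, with a bit saying whether it has moved during this epoch.
- The number $d_i$ and the incomplete last page of the log.
- A *directory* of the exiles whose home is $i$, in hash order. An entry has a short fingerprint, an initial ticket, and a *live* bit that is cleared when the exile is deleted.

In the directory, the initial ticket after $(j,k)$ is either $(j,k+1)$ or $(j+1,1)$. So each ticket after the first takes one bit. If the queue and the directory each have at most $B/50$ entries, the header takes $\frac3{50}B\log B+O(B)$ bits, which fits for large $C$.

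**Auxiliary dictionary.** The other half of the hidden bits of the home blocks stores a chained hash table with $m$ chains and its own hash function. It has room for $O(m)$ entries of $O(B)$ bits, and an access costs $O(1)$ expected transfers. It holds the completed log pages, indexed by queue and page number. There are at most $R/K=O(m)$ such pages.

**The tail.** Its dequeue count and incomplete log page stay in internal memory. Its tickets are divided into consecutive *chunks* of $B$, stored in ticket order. The front and back chunks are in memory. The others are full and occupy blocks $m+1,m+2,\dots$ in any order.

The auxiliary dictionary maps chunks to addresses and back, using $O(m)$ further entries. When a chunk becomes the front, it is loaded into memory and the last disk block is moved into its place. Maintaining the chunks through $t$ updates costs $O(1+t/B)$ expected transfers.

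### 4.2 Operations

**Search for $u$.** Read its home block, and stop if $u$ is a resident. Otherwise, *follow* the initial ticket of each live directory entry that has $u$'s short fingerprint.

To follow $(j,k)$, read $d_j$. If $k>d_j$, compare the ticket's holder with $u$. Otherwise read entry $k$ of log $j$, and follow the ticket there if its long fingerprint matches that of $u$. Each step costs $O(1)$ expected transfers.

**Insert $u$.** Make $u$ a resident of its home block. To make room, dequeue an exile from that block and enqueue it in the tail.

**Delete a resident.** Remove it. Dequeue an exile from the tail and enqueue it in that block.

**Delete an exile $u$.** Search for it and clear its live bit. Dequeue a record $w$ from the tail. If $w\ne u$, give $w$ the cell and ticket of $u$. If $w=u$, discard it and make the log entry null.

Each update performs one dequeue. Its log entry goes into the home block just read or into internal memory. The tail is nonempty before every update, since it starts with at least $R$ records.

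A ticket changes hands only when its holder is deleted. So the logs lead from the initial ticket of a live exile through exactly the tickets it has held, and searches are correct. All disk blocks remain full.

**Fallback.** Suppose some home block's queue or directory exceeds $B/50$ entries, or an insertion finds its block's queue empty. For the rest of the epoch, treat the records as an unsorted array whose end is in memory. Searches scan the array, insertions append, and deletions fill the hole with the last record. Each operation then costs $O(n)$.

By Chernoff bounds, with probability $1-O(n^{-3})$, every block $i$ satisfies $0.99B\le X_i\le1.01B$ and is home to fewer than $G$ of the distinct keys updated in the epoch. The second count has mean at most $R/m\le2K$, so it reaches $G$ with probability at most $2^{-G}$.

On this event every home block always has between $0.99B-G$ and $B-1$ residents, and its directory has at most $0.01B+G$ entries. No fallback then occurs. Fallback therefore adds $O(n^{-2})=O(\gamma)$ to the expected cost of an operation.

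### 4.3 Cost within an epoch

Fix a time. Let $S^*$ be the set of initial keys not yet deleted during the epoch, so $|S^*|\ge N/2$. Every live exile belongs to $S^*$.

For $w\in S^*$, let $a(w)$ be the number of times $w$ has been dequeued, plus $1$ if it is an exile that began outside the first tail chunk. Put $a(w)=0$ if fallback has occurred.

Following $w$'s own directory entry, and deleting $w$ if required, costs $O(a(w))$ expected transfers beyond its home block, apart from page and chunk maintenance. In particular, an exile with $a(w)=0$ is still in internal memory and costs nothing extra.

There have been at most $R$ dequeues, and at most $R$ tail records began outside the first chunk. Queue $i\le m$ began with at most $G+(B-X_i)^+$ records. The variable $X_i$ has mean at least $B$ and variance $O(B)$, so $\mathbb E(B-X_i)^+=O(\sqrt B)$. Hence
$$\mathbb E\sum_{w\in S^*}a(w)\le2R+m\big(G+O(\sqrt B)\big)=O(\gamma N).$$

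No update so far in the epoch has named a key of $S^*$. The initial layout, the moves and the fallback rule depend on these keys only through their $z$-values. Permuting their $z$-values therefore permutes the numbers $a(w)$, so all the $a(w)$ have the same expectation. Thus $\mathbb E\,a(w)=O(\gamma)$ for every $w\in S^*$.

A search may also follow entries of other keys. The moves do not depend on fingerprints. Each of the at most $B$ other entries matches the short fingerprint with probability at most $B^{-2}$. It then costs $O(1)$, unless the long fingerprint also matches, which has probability at most $n^{-3}$ and costs $O(n)$. Since $B\le n$, these entries contribute $O(1/B)$ in total.

Queries therefore cost $1+O(\gamma)$ in expectation. Updates also pay for completed log pages and for chunk maintenance, which adds $O(1/K)$ amortized and $O(1)$ per epoch.

### 4.4 Reorganization

It remains to build the next epoch's layout in $O(N/B)$ transfers. This adds $O(N/(BR))=O(1/K)=O(\gamma)$ per update. We use four steps.

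1. Scan the table and split its records into three sequences: the residents, the unmoved exiles in home blocks, and all others. Sorting within each scanned block makes the first two sequences sorted by $z$.
2. Sort the third sequence by binary merge sort. It has at most $3R+B$ records, so this costs $O(1+R\lambda/B)=O(N/B)$. Then merge the three sequences.
3. Homes are monotone in $z$ for every $m$. So one pass separates the new residents from the new exiles, and another combines them into the new home blocks and tail chunks.
4. Move the blocks to their final addresses. Two synchronized scans, one over the exiles and one over their homes, write the headers, empty the auxiliary dictionary, and put the chunks in ticket order.

No scratch disk space is needed. Only $O(1)$ sequences are in use at a time, using the usual four-tape merge sort. Keep the two ends of each sequence in memory and link its full blocks through their hidden bits. This loses no information, because the logical order within each block is either irrelevant or sorted by $z$.

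Reading a block vacates its address. A block is written to a vacant address if there is one, and is appended otherwise. Only $O(1)$ addresses are vacant at a time, because memory holds only $O(B)$ records. Blocks produced in step 3 carry their final addresses in hidden bits. Each swap or move in step 4 can therefore put one block in its final place.

After a fallback we sort all the records, which adds $O(n^{-3}\cdot n\log n)$ in expectation. After an in-memory epoch, reorganization costs $O(1)$, or $O(1/B)$ per update. This proves Theorem 3. ∎

## 5. Proof of Theorem 4

We take a union bound over memory states, in the manner of Wei, Yi and Zhang [14]. Fix the structure's random bits and put $m=\lfloor(1+B^{-1/2})N/B\rfloor$. Each memory state determines a map $\phi$ from keys to $[m]$, giving the first block that a query reads. If the query reads no block, choose the value arbitrarily.

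Draw $N$ independent uniform keys. For a fixed $\phi$, let $X_j$ count those mapped to block $j$, and put $Y_\phi=\sum_j(X_j-B)^+$.

The function $p\mapsto\mathbb E(\mathrm{Bin}(N,p)-B)^+$ is convex, since its second derivative is $N(N-1)$ times an expected second difference of a convex function. Hence
$$\mathbb EY_\phi\ge m\,\mathbb E\big(\mathrm{Bin}(N,1/m)-B\big)^+.$$
This binomial has mean at least $B-\sqrt B$ and standard deviation at least $\sqrt B/2$. By the Berry–Esseen theorem, for large $C'$ it exceeds $B+\sqrt B$ with probability bounded below by a positive constant. So $\mathbb EY_\phi\ge2c_1N/\sqrt B$ for an absolute constant $c_1>0$.

Changing one key changes $Y_\phi$ by at most $1$. McDiarmid's inequality gives
$$\Pr[Y_\phi<c_1N/\sqrt B]\le e^{-2c_1^2N/B}.$$
There are at most $2^{cN/B}$ memory states, and the keys are distinct with probability at least $1-1/N$. Take $c$ small and $C'$ large. Then a uniformly random $N$-set has $Y_\phi\ge c_1N/\sqrt B$ for every state simultaneously, with probability at least $1/2$.

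Consider the state actually used for the set. At least $Y_\phi$ records are absent from the block to which $\phi$ maps them. Each of these needs two transfers unless it is in memory, and every record outside memory needs at least one. The expected cost of querying a random stored key is therefore at least
$$1+\frac{c_1}{2\sqrt B}-\frac{2c}{B}\ge1+\frac c{\sqrt B}.$$
Averaging over the random bits completes the proof. ∎

## References

1. M. A. Bender, B. C. Kuszmaul, W. Kuszmaul. Linear probing revisited: Tombstones mark the death of primary clustering. arXiv:2107.01250; FOCS 2021.
2. M. Braverman, W. Kuszmaul. Tight analyses of ordered and unordered linear probing. FOCS 2024; arXiv:2501.11582.
3. A. Krapivin, W. Kuszmaul, Y. Wang. Linear probing with non-greedy insertions. arXiv:2607.17494.
4. O. Zamir. Locality in open addressing hash tables. Preprint, 2026. Results as described in [3, 8].
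5. P. Sanders. Hashing with linear probing and referential integrity. arXiv:1808.04602.
6. M. S. Jensen, R. Pagh. Optimality in external memory hashing. *Algorithmica*, 2008.
7. M. A. Bender, W. Kuszmaul, R. Zhou. Optimal non-oblivious open addressing. arXiv:2503.13628.
8. A. Conway, H. Komlós, W. Kuszmaul. Catalan hashing: Efficient linear probing for variable-length items. arXiv:2611.05235.
9. M. Ajtai, J. Komlós, G. Tusnády. On optimal matchings. *Combinatorica*, 1984.
10. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.*, 1963.
11. D. Dubhashi, D. Ranjan. Balls and bins: A study in negative dependence. *Random Structures & Algorithms*, 1998.
12. P. W. Shor. The average-case analysis of some on-line algorithms for bin packing. *Combinatorica*, 1986.
13. J. I. Munro. An implicit data structure supporting insertion, deletion, and search in $O(\log^2n)$ time. *J. Comput. Syst. Sci.*, 1986.
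14. Z. Wei, K. Yi, Q. Zhang. Dynamic external hashing: The limit of buffering. SPAA 2009; arXiv:0811.3062.
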